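\documentclass{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Differential equations driven by fractional Brownian motion with H\"older continuous coefficients of any order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the equation $dX=\sigma(X)dB$, after renormalization by a drift, for a fractional Brownian motion $B$ with Hurst parameter $H>\frac12$ and an elliptic coefficient $\sigma$ which is H\"older continuous of any order $\gamma>0$. The solutions are limits in law of Euler schemes with a counterterm. They are classified by their mean at one small time, and this mean can be prescribed.
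\end{abstract}

\section{Introduction}

This paper deals with the equation on $\R^d$
\begin{equation}
X_t=x+\int_0^t\sigma(X_r)dB_r, \label{sde}
\end{equation}
where $B$ is an $m$-dimensional fractional Brownian motion (fBm) with Hurst parameter $H\in(\frac12,1)$ and $\sigma$ is of class $C^\gamma_b$. Young's integral gives a meaning to (\ref{sde}) when $\gamma>\frac1H-1$, and the solution is unique when $\gamma>\frac1H$ (Lyons \cite{Ly}, Nualart and R\u{a}\c{s}canu \cite{NR}). Davie \cite{Da} showed that neither threshold can be lowered for general H\"older signals. For regular $\sigma$, Hu and Nualart \cite{HN} bounded the moments of the solution, estimated its dependence on $\sigma$, and obtained a smooth density in the elliptic case.

For Brownian motion much less is needed. By the theorem of Stroock and Varadhan \cite{SV}, an It\^o equation with a bounded continuous elliptic coefficient is well posed in law. It is natural to ask how much of this survives for the fBm. Improving on \cite{MP}, Matsuda and Mayorcas \cite{MM} proved pathwise uniqueness for elliptic $\sigma$ when $\gamma>\frac1{2H}$, and asked what a theory in law would require. Below Young's threshold the known results concern dimension one or coefficients with a special structure \cite{LNT,TV,HTV}. Uniqueness in law for additive noise and singular drift is studied in \cite{BM,La}.

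Our aim is to treat every uniformly elliptic $\sigma\in C_b^\gamma$, for every $\gamma>0$ and in every dimension. There is an obstruction: the fine oscillations of $\sigma$ turn part of the noise into a drift, and this drift can diverge (Proposition \ref{p.div}). We prove that it is the only obstruction. Fix a small time $T$. For each small step $h$ (both are powers of two) we find a function $b_h$ such that the scheme
\begin{equation}
X^h_{t+h}=X^h_t+\sigma(X^h_t)(B_{t+h}-B_t)+h\,b_h(X^h_t),\qquad X^h_0=x, \label{euler}
\end{equation}
satisfies
\begin{equation}
EX^h_T=x\quad\text{for all }x\in\R^d. \label{norm}
\end{equation}
As $h\to0$, the pair $(X^h,B)$ converges in law, the marginals of $X^h$ converge in total variation at a polynomial rate, and the limit satisfies
\begin{equation}
\|X_t-X_s-\sigma(X_s)(B_t-B_s)\|_{L^q}\le C_q|t-s|^{H+\kappa} \label{exp}
\end{equation}
for some $\kappa>0$ and all $q$ (Theorem \ref{t.ex}). For Brownian motion, (\ref{norm}) holds with $b_h=0$ and selects the It\^o solution.

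Our second result identifies the limit without reference to a scheme. Following Davie \cite{Da} and Gubinelli \cite{Gu}, we use the expansion (\ref{exp}) as the definition of a solution. We impose it on a flow of kernels, in the spirit of Le Jan and Raimond \cite{LR}, whose transition over a time interval uses only the increments of $B$ in that interval. Since $H+\kappa$ may be less than one, the expansion does not see a drift. We show that a solution is determined by the single function $x\mapsto EX_T$ for $T$ small (Theorem \ref{t.un}), that this function can be any small $C^{1+\kappa/H}$ perturbation of the identity, and that every solution is a limit of schemes (\ref{euler}). Moreover the solution depends continuously on $\sigma$ in the uniform norm (Corollary \ref{c.all}). As for singular stochastic partial differential equations \cite{Ha}, there is thus a family of solutions, and a normalization picks one of them. The solutions are weak ones, and we make no claim that $X$ is a function of $B$.

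Both results come from one stability estimate (Theorem \ref{t.main}). When the time scale is multiplied by $K$, a perturbation of the mean displacement is amplified by $K^{1-H}$, while any other perturbation is amplified at most by $\log K$. This is a renormalization group argument of the kind used for random environments by Bricmont and Kupiainen \cite{BK} and by Sznitman and Zeitouni \cite{SZ}. In place of the Markov property we use a representation of $B$ by compactly supported pulses, related to the micropulses of \cite{CM} and to finite range decompositions \cite{BGM}.

\section{Pulses and flows of kernels}

Throughout, $\sigma:\R^d\to\R^{d\times m}$ satisfies
\begin{equation}
|\sigma(x)|\le\Lambda,\qquad |\sigma(x)-\sigma(y)|\le\Lambda|x-y|^\gamma,\qquad \sigma\sigma^*\ge\Lambda^{-1}\Id . \tag{H}
\end{equation}
Decreasing $\gamma$ if necessary, we assume $0<\gamma\le\min(\frac12,\frac1H-1)$. We write $\|\cdot\|_q$ for the norm of $L^q(\Omega)$ and $\|\cdot\|$ for that of $L^\infty(\R^d)$.

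Constants may depend on $H,d,m,\gamma,\Lambda$ and on the exponents and moment bounds in the hypotheses. They do not depend on time scales unless we say so. The letter $Z$ denotes a nonnegative random variable with $\|Z\|_q\le C_q$ for every finite $q$. It may change from line to line and depend on the intervals and scales considered, but not on space variables or test functions.

Fix an even function $\varphi\ge0$ in $C_c^\infty(-\frac12,\frac12)$ with $\widehat\varphi(\xi)\asymp e^{-\sqrt{|\xi|}}$. For instance, multiply the symmetric $\frac12$-stable density by $\eta*\eta$, where $\eta\ge0$ is an even bump function of Gevrey order $\frac32$. A \emph{pulse} of length $\ell$ is a function $\psi(t)=\varphi((t-u)/\ell)$. It is \emph{inside} an interval $I$ if $[u-\frac\ell2,u+\frac\ell2]\subset I$. Let $\nu(d\psi)=c\,\ell^{2H-4}du\,d\ell$. By scaling we can choose $c$ so that
\[
\int\psi(s)\psi(t)\nu(d\psi)=H(2H-1)|t-s|^{2H-2}.
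\]
If $W$ is an $\R^m$-valued white noise with intensity $\nu$, then $B(f)=\int\langle f,\psi\rangle W(d\psi)$ is the Wiener integral of $f$ with respect to a fBm. We work with this realization and set $B_I=B(1_I)$.

Let $E_I$ be the conditional expectation which integrates out the restriction of $W$ to the pulses inside $I$. The increments of $B$ outside $I$ do not depend on these pulses, and $B_I-E_IB_I$ has covariance $v|I|^{2H}\Id$ with $v>0$. For $J\subset I$, we denote by $J^-$ and $J^+$ the parts of $I$ before and after $J$. Let $\mathcal U_J$ be the $\sigma$-field generated by the variables $E_JB(f)$, where $f$ is a step function supported in $J$.

\begin{lemma}\label{l.mix}
Let $J\subset I$ with $|J^\pm|\ge n|J|$.
\begin{description}
\item[(i)] If $1<p<q<\infty$ and $n\ge n(p,q)$, then $\|E_IY\|_q\le\|Y\|_p$ for all $\mathcal U_J$-measurable $Y$.
\item[(ii)] Let $V^\pm=E_{J^\pm}B_{J^\pm}+\zeta^\pm$, where $\zeta^\pm$ are centered Gaussian vectors with covariance $\frac v2|J^\pm|^{2H}\Id$, independent of each other and of $W$. Let $\mathcal V$ be generated by $V^\pm$ and by the restriction of $W$ to the pulses not inside $I$. If $n\ge n_0$, there is a random variable $\rho$ with $\|\rho\|_2\le Cn^{H-1}$ such that, for a regular version of the conditional law,
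\[
|E[Y|\mathcal V]-EY|\le\rho\,\|Y\|_2
\]
simultaneously for all $Y\in L^2(\mathcal U_J)$.
\end{description}
\end{lemma}

\begin{proof}
We may take $J=[0,1]$, $n\ge9$ and, the components being independent, $m=1$. For $f$ supported in $J$, let $s(f)^2$ be the variance of $E_JB(f)$. The pulses with length in $(1,2)$ give
\[
s(f)^2\ge c\int|\widehat f(\xi)|^2e^{-3\sqrt{|\xi|}}d\xi .
\]
Take a Gevrey cutoff $\chi$ equal to one on $J$, with $|\widehat\chi(\xi)|\le Ce^{-2\sqrt{|\xi|}}$. For a pulse of length $\ell\ge9$,
\[
|\widehat{\chi\psi}(\xi)|\le C\int e^{-2\sqrt{|\xi-\xi'|}}\,\ell e^{-\sqrt{\ell|\xi'|}}d\xi'\le Ce^{-2\sqrt{|\xi|}},
\]
and therefore
\begin{equation}
|\langle f,\psi\rangle|=|\langle f,\chi\psi\rangle|\le Cs(f). \label{pulse}
\end{equation}
Let $e_i=E_JB(f_i)$ be an orthonormal basis of the Gaussian space generating $\mathcal U_J$. By (\ref{pulse}), $\sum_i\langle f_i,\psi\rangle^2\le C$. The pulses which meet $J$ and are not inside $I$ have length at least $n$, so their total measure is at most $Cn^{2H-2}$. Thus $\sum_i\|E_Ie_i\|_2^2\le Cn^{2H-2}$. Nelson's theorem \cite[Chapter 5]{Ja} states that the second quantization of an operator of norm at most $\sqrt{(p-1)/(q-1)}$ is a contraction from $L^p$ to $L^q$. This proves (i).

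Let $\widetilde V^\pm$ be $V^\pm$ with the contribution of the pulses not inside $I$ removed. Because of $\zeta^\pm$, the covariance matrix of the two variables $|J^\pm|^{-H}\widetilde V^\pm$ is at least $\frac v2\Id$. Using the Cauchy--Schwarz inequality for lengths below $9$ and (\ref{pulse}) for the others, we get
\[
|E[E_JB(f)\,\widetilde V^\pm]|\le Cs(f)\Big(1+\int_9^\infty\min(\ell,|J^\pm|)\ell^{2H-3}d\ell\Big)\le Cs(f)|J^\pm|^{2H-1}.
\]
Hence $\sum_i\|E[e_i|\mathcal V]\|_2^2\le Cn^{2H-2}$. This sum equals $\sum_i\rho_i^2$, where $\rho_i$ are the canonical correlations of the two Gaussian spaces. By Mehler's formula, for large $n$ their joint law has a density $\phi$ with respect to the product of the marginals, and
\[
\|\phi-1\|_{L^2}^2=\prod_i(1-\rho_i^2)^{-1}-1\le Cn^{2H-2}.
\]
Take for $\rho$ the $L^2$ norm of $\phi-1$ in the first variable.
\end{proof}

We use two kinds of time sets: the dyadic rationals, and $h\mathbb Z$ with $h$ a power of two. From now on intervals have their endpoints in the time set. Kernels on $\R^d$ are composed from left to right, and the kernel attached to an interval of length zero is the identity.

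\begin{definition}
A \emph{flow} is a family of random Markov kernels $Q_I(x,dy)$ such that:
\begin{description}
\item[(a)] $Q_{[s,t]}(x,\cdot)$ is a Borel function of $t-s$, $x$ and $(B_{s+r}-B_s)_{0\le r\le t-s}$;
\item[(b)] the kernel $P_I=E_IQ_I$ is absolutely continuous in $y$;
\item[(c)] $Q_{[s,t]}Q_{[t,u]}=Q_{[s,u]}$.
\end{description}
Let $\delta>0$, $N=(N_q)_{q\ge1}$ and $T\le1$. A flow indexed by the dyadic rationals is a \emph{solution of class} $(\delta,N,T)$ if, for $|I|\le T$ and $q\ge1$,
\begin{equation}
\|r_q(I)\|_q\le N_q|I|^{H+\delta},\quad r_q(I)^q:=\sup_xE_I\!\int|y-x-\sigma(x)B_I|^qQ_I(x,dy). \label{sol}
\end{equation}
\end{definition}

Identities between kernels are understood for almost all $(x,\omega)$, and suprema in $x$ are essential suprema. By (b), composition respects this convention. The trajectories of a flow form, given $B$, the Markov chain with transitions $Q_I$. Condition (\ref{sol}) is the expansion (\ref{exp}) for starting points which, like $X_s$, do not depend on the pulses inside $I$. If $\sigma,b\in C^\infty_b$, the estimates of \cite{HN} give (\ref{sol}) with $\delta=1-H$ for the Young equation $dX=\sigma(X)dB+b(X)dt$.

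The kernel $P_I$ is $\mathcal U_I$-measurable. For a partition $J_1,\dots,J_n$ of $I$,
\begin{equation}
E_{J_1}\cdots E_{J_n}Q_I=P_{J_1}\cdots P_{J_n},\qquad P_I=E_I[P_{J_1}\cdots P_{J_n}]. \label{ck}
\end{equation}
As the mesh tends to zero, $E_{J_1}\cdots E_{J_n}$ tends strongly to the identity of $L^2$. So the kernels $P_J$ of short intervals determine the flow. We set
\[
U_I(x)=\int(y-x)P_I(x,dy),\qquad M_t(x)=EU_{[0,t]}(x),
\]
and call $M_t$ the \emph{mean displacement}. For a signed kernel $A$ let
\[
|A|_t=\sup_x\int\big(1+t^{-H}|y-x|\big)^2|A|(x,dy).
\]
This norm is submultiplicative and decreases with $t$. For a kernel attached to $I$ we abbreviate $|A_I|=|A_I|_{|I|}$.

For $a$ in the range of $\sigma$, let $\Gamma^a_I(x,\cdot)=E_I\delta_{x+aB_I}$. This is the Gaussian law with mean $x+aE_IB_I$ and covariance $v|I|^{2H}aa^*$. Put $\Gamma_I(x,\cdot)=\Gamma_I^{\sigma(x)}(x,\cdot)$. Uniformly in $a$ and $a'$,
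\begin{equation}
|\Gamma_I^a|\le Z,\qquad|\Gamma^a_I-\Gamma^{a'}_I|\le Z|a-a'|. \label{gauss}
\end{equation}
We say that a flow is \emph{$\kappa$-regular up to $T$} if
\begin{equation}
|P_I-\Gamma_I|\le Z|I|^\kappa\qquad\text{for }|I|\le T. \label{reg}
\end{equation}
The next proof follows the method of \cite{FP,DR}.

\begin{proposition}\label{p.llt}
A solution of class $(\delta,N,T)$ is $\frac\delta4$-regular up to $T$.
\end{proposition}

\begin{proof}
Let $I=[0,t]$ and fix $x$. For $u=2^{-j}t$ let $p_u=E_I[P_{[0,t-u]}\Gamma_{[t-u,t]}](x,\cdot)$. Then $\|\nabla p_u\|_{L^1}\le Cu^{-H}$. By (\ref{sol}), the Wasserstein distance $W_1$ from $p_u$ to $P_I(x,\cdot)$ is at most $Zu^{H+\delta}$. Mollifying at scale $\ell=u^{H+\delta/2}$ we obtain
\[
\|p_u-p_{u/2}\|_{L^1}\le C\ell u^{-H}+Z\ell^{-1}u^{H+\delta}\le Zu^{\delta/2}.
\]
Since $p_t=\Gamma_I(x,\cdot)$, summation bounds the total variation of $(P_I-\Gamma_I)(x,\cdot)$ by $Zt^{\delta/2}$. The Cauchy--Schwarz inequality and (\ref{sol}) with $q=4$ give the weighted bound.
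\end{proof}

\section{Estimates for flows of kernels}

In this section $0<\kappa<H\gamma$ and $\alpha=\kappa/H$. The numbers $h<T\le1$ are powers of two, the time set is $h\mathbb Z$, and a \emph{scale} is a power of two in $[h,T]$.

We compare a flow $Q$ with a family $Q'$. The latter is either a second flow, or the \emph{frozen family} $Q'_I(x,\cdot)=\delta_{x+\sigma(x)B_I}$, for which $P'_I=\Gamma_I$ and $M'_t=0$. Set
\[
A_I=P_I-P'_I,\qquad Y_I=U_I-U'_I,\qquad\mu_t=M_t-M'_t,
\]
\[
D=\max_{t\text{ scale}}t^{-\kappa}\big\||A_{[0,t]}|\big\|_{3/2}.
\]
Note that $\|\mu_t\|\le Dt^{H+\kappa}$ for every scale $t$. We assume that for some $\varepsilon\ge0$, with $\varepsilon\ge T^{H\gamma-\kappa}$ in the frozen case,
\begin{equation}
|A_J|\le Z\big(h^{-H}\|\mu_h\|+\varepsilon h^\kappa\big),\quad\|Y_J-\mu_h\|\le Z\varepsilon h^{H+\kappa}\quad\text{if }|J|=h, \label{base}
\end{equation}
and we write $\bar D=D+\varepsilon$. Let
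\begin{align*}
\omega_1(f,\ell)&=\sup_{|z|\le\ell}\|f(\cdot+z)-f\|,\\
\omega_2(f,\ell)&=\sup_{|z|\le\ell}\|f(\cdot+z)+f(\cdot-z)-2f\|,\\
[f]_{h,T}&=T^{-H-\kappa}\|f\|+\sup_{\ell\ge h^H}\ell^{-1-\alpha}\omega_2(f,\ell).
\end{align*}
Finally, for $\theta\in[0,1]$ let $\mu^\theta_t=\theta\mu_t+(1-\theta)\mu_{t/2}$. The main case is $\theta=1$. The other values serve for a continuation argument in Section 4.

\begin{theorem}\label{t.main}
Suppose that $Q$ and $Q'$ are $\kappa$-regular up to $T$ and satisfy (\ref{base}). There are constants $C$ and $T_0>0$, independent of $h$, $T$, $\varepsilon$ and $\theta$, such that
\[
D\le C\big([\mu_T^\theta]_{h,T}+\varepsilon\big)\qquad\text{if }T\le T_0 .
\]
\end{theorem}

The proof needs three lemmas. For any partition of $I$, a telescoping sum of the kernels $Q_{J^-}Q'_{J\cup J^+}$ gives
\begin{equation}
A_I=\sum_JE_I\big[P_{J^-}(A_JP'_{J^+}+S_J)\big],\qquad|S_J|_{|I|}\le Z\varepsilon|J|^\kappa. \label{duh}
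\end{equation}
Here $S_J=0$ if $Q'$ is a flow. In the frozen case
\[
S_J(x,\cdot)=\int\Gamma_J(x,dy)\big(\Gamma^{\sigma(y)}_{J^+}-\Gamma^{\sigma(x)}_{J^+}\big)(y,\cdot),
\]
whose norm is at most $Z|J|^{H\gamma}$ by (\ref{gauss}).

For each $n$, an interval $I$ has a \emph{Whitney partition} with these properties: the lengths of the pieces are scales, there are at most $Cn$ pieces of each length, and each piece $J$ satisfies $|J|=h$ or $|J^\pm|\ge n|J|$. To obtain it, take the maximal dyadic intervals with the last property, together with the remaining intervals of length $h$.

\begin{lemma}\label{l.mom}
Assume only (\ref{base}) and $|P_I|+|P'_I|\le Z$ for $|I|\le T$. Then $|A_I|\le Z\bar D|I|^\kappa$ for $|I|\le T$.
\end{lemma}

\begin{proof}
Fix $q\ge2$ and apply (\ref{duh}) to a Whitney partition with $n$ large. We have
\[
E_I[Z|A_J|]\le(E_IZ^5)^{1/5}\big(E_I|A_J|^{5/4}\big)^{4/5}.
\]
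If $|J|>h$, Lemma \ref{l.mix}(i) with $p=6/5$ bounds the $L^{2q}$ norm of the last factor by $\||A_J|\|_{3/2}\le D|J|^\kappa$. If $|J|=h$ we use (\ref{base}). Finally, $\sum_J|J|^\kappa\le Cn|I|^\kappa$.
\end{proof}

The second lemma is a Schauder estimate.

\begin{lemma}\label{l.sch}
Let $Q$ be a flow which is $\kappa$-regular up to $T$, and let $|I|\le T$.
\begin{description}
\item[(i)] If $h^H\le\ell\le|I|^H$ and $\lambda=\ell/|I|^H$, then for all $f$ with $\omega_1(f,|I|^H)\le1$,
\[
\omega_1(P_If,\ell)\le Z\lambda,\qquad\omega_2(P_If,\ell)\le Z(\lambda^{3/2}+\lambda\ell^\alpha).
\]
\item[(ii)] If $h^H\le\ell\le T^H$, then $\omega_1(U_I,\ell)\le ZT^\kappa\ell$ and $\omega_2(U_I,\ell)\le Z\ell^{1+\alpha}$.
\end{description}
\end{lemma}

\begin{proof}
(i) Let $J$ be an initial segment of $I$ with $r=|J|^H\ge\ell$. For any $g$ we have $|g(y)-g(x)|\le(1+|y-x|/r)\,\omega_1(g,r)$. By (\ref{reg}) and (\ref{gauss}), on the ball of radius $\ell$ around $x$ the function $P_Jg$ differs from $\Gamma^{\sigma(x)}_Jg$ by at most $Zr^\alpha\omega_1(g,r)$. Moreover $\|\nabla^i\Gamma_J^ag\|\le Cr^{-i}\omega_i(g,r)$ for $i=1,2$, because the derivatives of a centered Gaussian density have integral zero and the second ones are even. By (\ref{ck}),
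\begin{equation}
\omega_i(P_If,\ell)\le E_I\big[C(\ell/r)^i\omega_i(P_{J^+}f,r)+Zr^\alpha\omega_1(P_{J^+}f,r)\big]. \label{camp}
\end{equation}
Also $\|P_{I'}f-f\|\le Z$ for every $I'\subset I$, so the moduli of $P_{I'}f$ up to distance $|I|^H$ are at most $Z$. We may therefore assume that $\lambda$ is small. Each of the three iterations below then uses less than half of $I$. Radii are rounded so that their $\frac1H$-th powers lie in $h\mathbb Z$.

First fix $\eta>0$ and an integer $n\ge1/(\eta\alpha)$. Apply (\ref{camp}) with $i=1$ successively with the radii $\lambda^{1-j/n}|I|^H$, $1\le j\le(1-\eta)n$. Each step contributes a factor $Z\lambda^{1/n}$, and the number of steps does not depend on $\lambda$. Renaming $\eta$, we find $\omega_1(P_If,\ell)\le Z\lambda^{1-\eta}$ for every $\eta>0$.

Next use (\ref{camp}) once, with $i=2$ and $r=\lambda^{1-\alpha/3}|I|^H$. Since $\omega_2\le2\omega_1$, the previous bound with $\eta=\alpha/6$ gives
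\[
\omega_2(P_If,\ell)\le Z\lambda^{2\alpha/3}\lambda^{(1-\alpha/3)(1-\eta)}\le Z\lambda^{1+\alpha/6}.
\]
Iterating the inequality $2\omega_1(g,\ell)\le\omega_1(g,2\ell)+\omega_2(g,\ell)$ up to distance $|I|^H$, we obtain $\omega_1(P_If,\ell)\le Z\lambda$.

Finally iterate (\ref{camp}) with $i=2$ along a geometric sequence of radii $r_j$ going from $\ell$ to a fixed fraction of $|I|^H$. Choose its ratio so large that $C(r_{j-1}/r_j)^2\le(r_{j-1}/r_j)^{3/2}$. With the bound on $\omega_1$ just proved,
\[
\omega_2(P_If,\ell)\le Z\lambda^{3/2}+\sum_jZ(\ell/r_j)^{3/2}r_j^{1+\alpha}|I|^{-H}.
\]
This proves (i), because $\alpha<\frac12$.

(ii) By (\ref{reg}), $\|U_J-\sigma E_JB_J\|\le Z|J|^{H+\kappa}$. Hence
\begin{equation}
\omega_1(U_J,r)\le Zr^{1+\alpha}\qquad\text{for }|J|^H\le r\le1. \label{U}
\end{equation}
We may thus assume that $I=[0,t]$ and $\ell=u^H$ for a scale $u<t$. Cutting $I$ at the points $u,2u,4u,\dots$ we get
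\[
U_I=E_I\Big[U_{[0,u]}+\sum_{u\le s<t}P_{[0,s]}U_{[s,2s\wedge t]}\Big],
\]
where $s$ runs over scales. By (i) and (\ref{U}), the term with index $s$ contributes $Z\ell s^\kappa$ to $\omega_1$ and
\begin{equation}
Z\ell^{1+\alpha}\big((\ell/s^H)^{1/2-\alpha}+s^\kappa\big) \label{term}
\end{equation}
to $\omega_2$. Summing over $s$ gives (ii).
\end{proof}

The third lemma is the change of scale. For scales $\tau\le t$ define the convolution operator
\[
L^a_tf(x)=\sum_{0\le k<t/\tau}Ef(x+aB_{[0,k\tau]}).
\]

\begin{lemma}\label{l.rg}
Under the assumptions of Theorem \ref{t.main}, let $\tau$ and $t=K\tau$ be scales with $K\ge2$. Then
\begin{equation}
t^{-\kappa}\big\||A_{[0,t]}|\big\|_{3/2}\le C\bar D\big(K^{-\kappa}\log K+KT^\kappa\big)+CK\big(\varepsilon+\tau^{-H-\kappa}\|\mu_\tau\|\big), \label{rg1}
\end{equation}
and for almost every $x$,
\begin{equation}
|\mu_t(x)-L_t^{\sigma(x)}\mu_\tau(x)|\le Ct^H\tau^\kappa\big(\bar D\,1_{\{\tau>h\}}+K(\bar DT^\kappa+\varepsilon)\big). \label{rg2}
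\end{equation}
\end{lemma}

\begin{proof}
Apply (\ref{duh}) to the partition of $I=[0,t]$ into $K$ intervals of length $\tau$. Set $e=\bar D\tau^\kappa$ and $n_J=\min(|J^-|,|J^+|)/\tau$. By Lemma \ref{l.mom}, $|A_J|\le Ze$ and $\|Y_J\|\le Ze\tau^H$. Fix $x$, and let $a=\sigma(x)$ and $w(y)=(1+t^{-H}|y-x|)^2$. We estimate $A_IF(x)$ for $|F|\le w$. All bounds will be uniform in $x$ and $F$.

\emph{Step 1: reduction to Gaussian kernels.} The terms $S_J$ contribute $ZK\varepsilon\tau^\kappa$. Replacing $P_{J^-}$ and $P'_{J^+}$ by $\Gamma_{J^-}$ and $\Gamma_{J^+}$ costs $Zet^\kappa$ for each $J$. Next we replace $\Gamma_{J^+}$ by $\Gamma^a_{J^+}$. Separating the cases $|y-z|\le t^H$ and $|y-z|>t^H$, we find
\[
|\sigma(y)-a|\,w(y)\le Cw(z)\big(|z-x|^\gamma+t^{H\gamma}+K^{-2H}\big)\big(1+\tau^{-H}|y-z|\big)^2 .
\]
By (\ref{gauss}), this replacement costs $Ze(t^{H\gamma}+K^{-2H})$ for each $J$. The intervals with $n_J<n_0$ contribute $Ze$. Since $2H>1$,
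\[
\Big|A_IF(x)-\sum_{n_J\ge n_0}E_I\big[\Gamma^a_{J^-}A_J\Gamma^a_{J^+}F(x)\big]\Big|\le Ze(1+Kt^\kappa)+ZK\varepsilon\tau^\kappa .
\]

\emph{Step 2: Taylor expansion.} With the notation of Lemma \ref{l.mix}(ii), let $G^\pm(z,\cdot)$ be the Gaussian law with mean $z+aV^\pm$ and covariance $\frac v2|J^\pm|^{2H}aa^*$. These kernels are $\mathcal V$-measurable, and their averages over $\zeta^\pm$ are $\Gamma^a_{J^\pm}$. Letting $E_I$ also integrate $\zeta^\pm$, we can substitute them for $\Gamma^a_{J^\pm}$. The function $u=G^+F$ satisfies $|\nabla^iu|\le Z|J^+|^{-iH}w$ for $i=0,1,2$. Therefore
\[
|u(y)-u(z)-\nabla u(z)\cdot(y-z)|\le Zw(z)|J^+|^{-2H}|y-z|^2 .
\]
This follows from Taylor's formula if $|y-z|\le|J^+|^H$, and from the triangle inequality otherwise. As $A_J$ has zero mass, the term with index $J$ equals
\begin{equation}
E_I\big[G^-(Y_J\cdot\nabla u)(x)\big] \label{first}
\end{equation}
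up to an error $Ze(\tau/|J^+|)^{2H}$. These errors sum to $Ze$, again because $2H>1$.

\emph{Step 3: the first order term.} In (\ref{first}) we can replace $Y_J(z)$ by $E[Y_J(z)|\mathcal V]$. By Lemma \ref{l.mix}(ii), this differs from $\mu_\tau(z)$ by at most $C\rho e\tau^H$, uniformly in $z$. The terms with $\mu_\tau$ sum to at most $ZK\tau^{-H}\|\mu_\tau\|$. The remaining terms are bounded by a random variable whose $L^{3/2}$ norm is at most
\[
Ce\sum_{n_J\ge n_0}n_J^{H-1}(\tau/|J^+|)^H\le Ce\log K.
\]
This proves (\ref{rg1}).

\emph{Step 4: the mean.} Integrating $y-x$ in (\ref{duh}) gives
\[
\mu_t=\sum_JE\big[P_{J^-}(Y_J+A_JU'_{J^+})\big]+O(K\varepsilon t^H\tau^\kappa).
\]
Inequality (\ref{U}) also holds for $U'$, so $\|A_JU'_{J^+}\|\le Zet^{H+\kappa}$. Replacing $P_{J^-}$ by $\Gamma_{J^-}$ in front of $Y_J$ costs no more than that. Now $\sum_JE\Gamma_{J^-}\mu_\tau(x)=L^{\sigma(x)}_t\mu_\tau(x)$, and as in Step 3,
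\[
\sum_J|E\Gamma_{J^-}(Y_J-\mu_\tau)(x)|\le Ce\tau^H\sum_J(1+n_J)^{H-1}\le Cet^H .
\]
If $\tau=h$, then (\ref{base}) bounds the left-hand side by $CK\varepsilon h^{H+\kappa}$ instead. This proves (\ref{rg2}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.main}]
Let $\mu_*=\max_ss^{-H-\kappa}\|\mu_s\|$, the maximum being over scales. Fix $K$ large. For $t\ge Kh$ use (\ref{rg1}). For $t<Kh$ use (\ref{duh}) with pieces of length $h$, together with (\ref{base}). For $T$ small we obtain $D\le\frac12D+C(\mu_*+\varepsilon)$. Since $D$ is finite,
\begin{equation}
D\le C(\mu_*+\varepsilon). \label{Dmu}
\end{equation}
It remains to recover the means at all scales from $\mu_T^\theta$.

\emph{Step 1: high frequencies of the mean persist.} Let $u\le t$ be scales and $\ell=u^H$. Cut $[0,t]$ at $u,2u,4u,\dots$. If $Q'$ is a flow, then
\[
\mu_t=\sum_JE[P_{J^-}Y_J]+\sum_JE[P_{J^-}A_JU'_{J^+}].
\]
By Lemmas \ref{l.mom} and \ref{l.sch}(ii), $\|Y_J\|\le Z\bar D|J|^{H+\kappa}$ and $\|A_JU'_{J^+}\|\le Z\bar DT^\kappa|J|^{H+\kappa}$. As in (\ref{term}), the modulus $\omega_2(\cdot,\ell)$ of the second sum is at most $C\bar DT^\kappa\ell^{1+\alpha}$. The first sums for $t$ and for $T$ differ only by the terms $J=[s,2s]$ with $s\ge t$. Using (\ref{term}) again,
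\begin{equation}
\omega_2(\mu_T-\mu_t,\ell)\le C\bar D\ell^{1+\alpha}\big((\ell/t^H)^{1/2-\alpha}+T^\kappa\big). \label{hf}
\end{equation}
In the frozen case $\mu_t=\sum_JE[P_{J^-}U_J]$ with $U_J=\sigma E_JB_J+Y_J$. Since $\varepsilon\ge T^{H\gamma-\kappa}$, we have $\omega_1(U_J,|J|^H)\le Z\bar D|J|^{H+\kappa}$, and (\ref{hf}) follows in the same way.

Put $\eta=(\gamma-\alpha)/2$, so that $\eta<\frac12-\alpha$ and $1+\alpha+\eta<\frac1H$. For $t\ge2h$ and all $\ell\ge h^H$ we deduce
\begin{equation}
\omega_2(\mu_t^\theta,\ell)\le C\ell^{1+\alpha}\Big([\mu^\theta_T]_{h,T}+\bar D\big((\ell/t^H)^\eta+T^\kappa\big)\Big). \label{hf2}
\end{equation}
Indeed, this follows from (\ref{hf}) if $\ell\le(t/2)^H$, and from $\|\mu^\theta_t\|\le Dt^{H+\kappa}$ otherwise.

\emph{Step 2: deconvolution.} Let $\tau\le s\le t$ be scales with $\tau\le t/2$, and let $a$ be in the range of $\sigma$. We claim that
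\[
L^a_sf=\pi*\big(\theta L^a_tf+(1-\theta)L^a_{t/2}f\big),
\]
where $\pi$ is the sum of $\delta_0$ and an even integrable function, and
\begin{equation}
0\le\pi(\R^d)\le2s/t,\qquad\int(1+s^{-H}|z|)^{1+\alpha+\eta}|\pi|(dz)\le C. \label{pi}
\end{equation}
After a change of variables we may take $s=1$ and $aa^*=\Id$. The symbol of $\tau L^a_t$ is
\[
l_t(\xi)=\tau\sum_{0\le k\tau<t}e^{-(k\tau)^{2H}|\xi|^2/2}\asymp\tau+\min(t,|\xi|^{-1/H}).
\]
Set $l=\theta l_t+(1-\theta)l_{t/2}$ and $\widehat\pi=l_1/l$. The bound on $\pi(\R^d)=\widehat\pi(0)$ is clear.

The difference $l-l_1$ contains only terms with $k\tau\ge\frac12$. Hence on $\{|\xi|\ge1\}$ the function $\widehat\pi-1$ and all its derivatives are $O(e^{-c|\xi|^2})$. For $|\xi|\le2$ put $r=|\xi|+t^{-H}$. Then $l\asymp r^{-1/H}$, $|\nabla^jl|\le C_jr^{-1/H-j}$ and $|\nabla^jl_1|\le C_j$. Thus $|\nabla^j\widehat\pi|\le C_jr^{1/H-j}$. In a smooth dyadic partition of this region, the piece where $r\asymp2^{-i}$ contributes at most $C2^{-i/H}2^{i(1+\alpha+\eta)}$ to the integral in (\ref{pi}). These bounds are summable, which proves the claim.

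\emph{Step 3: conclusion.} Let $R$ and $K$ be new large powers of two. Given a scale $s$, take $t=\min(Rs,T)$ and $\tau=\max(s/K,h)$. Fix $x$ and let $a=\sigma(x)$. We apply (\ref{rg2}) at the times $s$, $t/2$ and $t$ (at time $\tau$ it is trivial), together with the bound
\[
\|L^{\sigma(y)}_t\mu_\tau-L^a_t\mu_\tau\|\le C(t/\tau)|y-x|^\gamma\|\mu_\tau\|
\]
and its analogue for $t/2$. By Step 2, for almost every $x$,
\[
|\mu_s(x)-\pi*\mu^\theta_t(x)|\le Cs^{H+\kappa}\big(R^HK^{-\kappa}\bar D+R^2K(\bar DT^\kappa+\varepsilon)\big).
\]
Since $\pi$ is even,
\[
|\pi*\mu_t^\theta(x)|\le\frac{2s}t\|\mu^\theta_t\|+\int\omega_2(\mu^\theta_t,|z|\vee s^H)|\pi|(dz).
\]
If $t=T$, this is at most $Cs^{H+\kappa}[\mu^\theta_T]_{h,T}$, because $H+\kappa<1$. If $t=Rs$, we use (\ref{hf2}), (\ref{pi}) and $R^{H+\kappa-1}\le R^{-H\eta}$. Altogether,
\[
\mu_*\le C[\mu_T^\theta]_{h,T}+C\bar D\big(R^{-H\eta}+R^HK^{-\kappa}+R^2KT^\kappa\big)+CR^2K\varepsilon .
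\]
Insert this in (\ref{Dmu}). Choosing first $R$, then $K$, and then $T_0$, we absorb the term containing $D$.
\end{proof}

\section{Renormalized equations driven by a fBm}

In this section $T$ and $h$ are again powers of two. We begin with uniqueness.

\begin{theorem}\label{t.un}
Assume (H). For every $\delta>0$ and $N$ there is $T_1>0$ such that, if $T\le T_1$, two solutions of class $(\delta,N,T)$ with the same mean displacement $M_T$ coincide.
\end{theorem}

\begin{proof}
Take $\kappa<\min(\delta/4,H\gamma)$ and restrict both solutions to $h\mathbb Z$. By Proposition \ref{p.llt} they are $\kappa$-regular and satisfy (\ref{base}) with $\varepsilon=h^{\delta/4-\kappa}$, uniformly in $h$. Theorem \ref{t.main} gives $D\le Ch^{\delta/4-\kappa}$. Letting $h\to0$, we see that $P_I=P'_I$ whenever $|I|\le T$ is a power of two. By (\ref{ck}) the flows coincide.
\end{proof}

We write $[g]_{0,T}$ for the norm $[g]_{h,T}$ with the supremum taken over all $\ell>0$. It is a rescaled $C^{1+\alpha}$ norm, with $\alpha=\kappa/H$. The normalization (\ref{norm}) is the case $g=0$ of the next theorem.

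\begin{theorem}\label{t.ex}
Assume (H) and let $0<\kappa<H\gamma$. There are $c_0,T_0>0$ and $N$ such that the following holds for all $T\le T_0$ and all continuous $g:\R^d\to\R^d$ with $[g]_{0,T}\le c_0$.
\begin{description}
\item[(i)] There is exactly one solution of class $(\kappa,N,T)$ with $M_T=g$.
\item[(ii)] For each $h<T$ there is a continuous function $b_h$, with $\|b_h\|\le h^{H+\kappa-1}$, such that the scheme (\ref{euler}) satisfies $EX^h_T=x+g(x)$ for all $x$, and such that (iii) holds.
\item[(iii)] Interpolate $X^h$ linearly. For every $x$, the pair $(X^h,B)$ converges in law in $C([0,\infty);\R^{d+m})$ to $(X,B)$, where $X$ is the trajectory of the solution in (i) started at $x$. It satisfies (\ref{exp}) for $|t-s|\le T$. For dyadic $t>0$ the variable $X_t$ has a density, and
\[
\sup_x\|\mathrm{Law}(X^h_t)-\mathrm{Law}(X_t)\|_{TV}\le C_{t,T}\,h^{\kappa/2}.
\]
\end{description}
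\end{theorem}

For $\beta\in C_b(\R^d;\R^d)$, let $Q^\beta$ be the flow on $h\mathbb Z$ whose transition over an interval $J$ of length $h$ is $x\mapsto x+\sigma(x)B_J+\beta(x)$. Denote its mean displacement by $M_t(\beta)\in C_b$, so that $M_h(\beta)=\beta$. For a power of two $t\ge h$, let $D_t(\beta)$ be the quantity $D$ for $Q^\beta$ and the frozen family, with $t$ in place of $T$. Set
\[
O_t=\{\beta\in C_b:D_t(\beta)<1\}.
\]
On $O_t$ we have $\|\beta\|<h^{H+\kappa}$. The one-step kernels $P_J$ are translates of $\Gamma_J$. So (\ref{base}) holds with any $\varepsilon\ge0$ for two such flows, and also for one such flow and the frozen family. The kernels are weakly continuous in $x$, so their norms control every $x$.

\begin{lemma}\label{l.eul}
If $\beta\in O_T$, then $Q^\beta$ is $\kappa$-regular up to $T$ and satisfies (\ref{sol}) with $\delta=\kappa$. The constants do not depend on $h$, $T$ or $\beta$.
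\end{lemma}

\begin{proof}
Let $v_I=\sup_x\int|y-x|^2P_I(x,dy)$. Then $\|v_J\|_{3/2}\le C|J|^{2H}$ if $|J|$ is a scale, and $v_J\le Zh^{2H}$ if $|J|=h$. By Minkowski's inequality, $v_I^{1/2}\le\sum_J(E_Iv_J)^{1/2}$ for any partition. Whitney partitions and Lemma \ref{l.mix}(i) now give $v_I\le Z|I|^{2H}$, that is, $|P_I|\le Z$. Regularity follows from Lemma \ref{l.mom}, applied with the frozen family and $\varepsilon=T^{H\gamma-\kappa}$.

For (\ref{sol}) we use a martingale decomposition, as in stochastic sewing \cite{Le}. Fix $q\ge2$ and $t_q>0$. Let $r_*$ be the maximum of $|I|^{-H-\kappa}\|r_q(I)\|_q$ over $|I|\le t_q\wedge T$, which is finite. Write $\mathcal R_I(x)$ for the displacement over $I$ of the scheme started at $x$, minus $\sigma(x)B_I$. For a partition of $I$, with $X_J$ the position at the left end of $J$,
\[
\mathcal R_I(x)=\sum_J(1-E_J)\mathcal R_J(X_J)+\sum_JE_J\mathcal R_J(X_J)+\sum_J(\sigma(X_J)-\sigma(x))B_J .
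\]
If $t=|I|\ge Kh$, take $K$ pieces of length at most $2t/K$. The first sum is a martingale when the pulses inside the pieces are revealed in order, and we apply Burkholder's inequality under $E_I$. By regularity, each term of the second sum is at most $Z|J|^{H+\kappa}$. In the third sum we use $|\sigma(X_J)-\sigma(x)|\le\Lambda|X_J-x|^\gamma$ and H\"older's inequality. This gives
\[
t^{-H-\kappa}\|r_q(I)\|_q\le\big(C_qK^{1/2-H}+C_{q,K}t^{H\gamma}\big)r_*+C_{q,K}.
\]
If $t<Kh$, pieces of length $h$ give the bound $C_{q,K}$ directly, since then $\mathcal R_J=\beta$. Choosing $K$ large and then $t_q$ small, we get $r_*\le C_q$. A longer interval splits into a bounded number of pieces of length at most $t_q\vee h$, and the same decomposition applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.ex}]
\emph{Step 1: the counterterm.} Fix $h$. For $t=2h,4h,\dots,T$ and $\theta\in[0,1]$ let $\Psi_{t,\theta}=\theta M_t+(1-\theta)M_{t/2}$. We apply Theorem \ref{t.main} to two schemes with $\varepsilon=0$, and to one scheme and the frozen family. By Lemma \ref{l.eul} and the inequality $[f]_{h,t}\le5h^{-H-\kappa}\|f\|$, we obtain for $\beta,\beta'\in O_t$
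\begin{align}
\|\beta-\beta'\|&\le C\|\Psi_{t,\theta}(\beta)-\Psi_{t,\theta}(\beta')\|, \label{inj}\\
D_t(\beta)&\le C\big([\Psi_{t,\theta}(\beta)]_{h,t}+t^{H\gamma-\kappa}\big). \label{apr}
\end{align}
Choose $c_0$ and $T_0$ so that $C(c_0+T_0^{H\gamma-\kappa})\le\frac12$. By (\ref{duh}), the maps $M_t$ and $D_t$ are Lipschitz on $\{\|\beta\|\le2h^H\}$, with constants depending on $h$. In particular $O_t$ is open.

We claim that $\Psi_{t,\theta}:O_t\to C_b$ is an open map whose image contains $0$. Suppose this is known for a given $t$ and $\theta=0$. We have
\[
\Psi_{t,\theta}\circ\Psi_{t,\theta'}^{-1}=\mathrm{id}+(\theta-\theta')(M_t-M_{t/2})\circ\Psi_{t,\theta'}^{-1},
\]
and by (\ref{inj}) the last composition is bounded and Lipschitz uniformly in $\theta'$. The identity plus a contraction is an open map on any open set. So openness passes from $\theta'$ to $\theta$ in steps of fixed size, and holds for all $\theta$. The contraction principle also shows that the set of $\theta$ for which $0\in\Psi_{t,\theta}(O_t)$ is open. This set is closed as well: along a convergent sequence of parameters the zeros are Cauchy by (\ref{inj}), and their limit has $D_t\le\frac12$ by (\ref{apr}). Hence the claim holds for all $\theta$.

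To start at $\theta=0$, note that $\Psi_{t,0}=M_{t/2}$ and $O_t\subset O_{t/2}$. By induction, $M_{t/2}$ is open on $O_{t/2}$ and has a zero $\beta$ with $D_{t/2}(\beta)\le Ct^{H\gamma-\kappa}$. For $t=2h$ this holds because $M_h$ is the identity and $D_h(0)=0$. Lemma \ref{l.mom} and (\ref{duh}) with two pieces give $D_t(\beta)\le Ct^{H\gamma-\kappa}<1$ if $T_0$ is small. This proves the claim.

In particular $M_T(O_T)$ is open and contains $0$. The set of $s\in[0,1]$ with $sg\in M_T(O_T)$ is therefore open and nonempty, and it is closed by (\ref{inj}) and (\ref{apr}). So there is a unique $\beta_h\in O_T$ with $M_T(\beta_h)=g$. We take $b_h=\beta_h/h$, and write $Q^h$ for the corresponding flow.

\emph{Step 2: convergence of the kernels $P^h_I$.} For $h'<h$, regard $Q^h$ and $Q^{h'}$ as flows on $h\mathbb Z$. Both are $\kappa$-regular, and they have the same $M_T$. Theorem \ref{t.main} applies with exponent $\kappa/2$ and $\varepsilon=h^{\kappa/2}$. Together with Lemma \ref{l.mom} it yields
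\begin{equation}
|P^h_I-P^{h'}_I|\le Zh^{\kappa/2}\qquad\text{for }|I|\le T. \label{cauchy}
\end{equation}
By (\ref{duh}) the same holds for longer intervals, with constants depending on $|I|/T$. Hence $P^h_I$ converges at this rate to an absolutely continuous kernel $P_I$, for every interval with dyadic endpoints.

\emph{Step 3: the limiting flow.} Let $f$ be bounded and continuous, and let $Y\in L^2$ satisfy $Y=E_{J_1}\cdots E_{J_n}Y$ for some partition of $I$. By (\ref{ck}),
\[
E[YQ^h_If(x)]\longrightarrow E[YP_{J_1}\cdots P_{J_n}f(x)].
\]
Such $Y$ are dense in $L^2$. By tightness, the joint law of the increments of $B$ in $I$ and the endpoint of the scheme therefore converges, and the limit is Borel in $x$. Disintegrating it defines a kernel $Q_I$ with property (a), such that $Q^h_If(x)\to Q_If(x)$ weakly in $L^2$. Consequently $E_{J_1}\cdots E_{J_n}Q_I=P_{J_1}\cdots P_{J_n}$ for every partition. With $n=1$ this gives (b) and $M_T=g$. It also shows that the two sides of (c) have the same image under $E_{J_1}\cdots E_{J_n}$ whenever $t$ is a point of the partition. Letting the mesh tend to zero we get (c).

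By Lemma \ref{l.eul}, the variables $r_q(I)^q$ of the schemes have $L^2$ norm at most $C_q|I|^{q(H+\kappa)}$. By lower semicontinuity, any weak limit point of them dominates $E_I\int|y-x-\sigma(x)B_I|^qQ_I(x,dy)$ for each $x$. So $Q$ is a solution of class $(\kappa,N,T)$, with $N$ independent of $T$ and $g$. Decreasing $T_0$ and using Theorem \ref{t.un}, we obtain (i).

The argument above applies equally to $E[Yf_1(X^h_{t_1})\cdots f_k(X^h_{t_k})]$ with dyadic $t_i$. Lemma \ref{l.eul} and Kolmogorov's criterion give tightness on path space, and Fatou's lemma gives (\ref{exp}). Finally, the law of $X_t$ is $EP_{[0,t]}(x,\cdot)$, so the last assertions of (iii) follow from (\ref{cauchy}).
\end{proof}

\begin{corollary}\label{c.all}
Assume (H).
\begin{description}
\item[(i)] Every solution, of any class, is one of those constructed in Theorem \ref{t.ex}, for suitable $\kappa$, $T$ and $g$.
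\item[(ii)] Let $\sigma'$ also satisfy (H), and let $X$ and $X'$ be given by Theorem \ref{t.ex} for $\sigma$ and $\sigma'$, with the same $\kappa$, $T$, $g$ and $x$. If $T_0$ is small enough, then for dyadic $t\le T$,
\[
\|\mathrm{Law}(X_t)-\mathrm{Law}(X'_t)\|_{TV}\le C\|\sigma-\sigma'\|^{1/2}.
\]
\end{description}
\end{corollary}

\begin{proof}
(i) By Proposition \ref{p.llt}, a solution is $2\kappa$-regular for some $\kappa<H\gamma/2$. Lemma \ref{l.sch}(ii) with exponent $2\kappa$ and $h\to0$, together with (\ref{reg}), gives $[M_T]_{0,T}\le CT^\kappa$ for all small $T$. In particular $M_T$ has a continuous version. Apply Theorem \ref{t.ex} with $g=M_T$, and then Theorem \ref{t.un}.

(ii) If $\|\sigma-\sigma'\|\ge(T/2)^\kappa$, the bound follows from (\ref{gauss}) and (\ref{reg}). Otherwise choose $h<T$ with $h^\kappa\asymp\|\sigma-\sigma'\|$. By (\ref{gauss}), the restrictions of both flows to $h\mathbb Z$ are $\kappa$-regular with respect to $\sigma$. So the proof of (\ref{cauchy}) applies.
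\end{proof}

The constants in Theorem \ref{t.ex} are uniform over the coefficients satisfying (H). Our last result shows that, for small $\gamma$, this cannot be achieved without a counterterm, nor with bounded ones.

\begin{proposition}\label{p.div}
Let $d=m=2$ and $\gamma<\frac{1-H}{2H}$, and fix $T$. There are coefficients $\sigma_h$, satisfying (H) with a fixed $\Lambda$ and converging uniformly to $\Id$, such that for small $h$ the scheme (\ref{euler}) with coefficient $\sigma_h$ has the following properties. If $b_h=0$, then $|EX^h_T-x|\ge ch^{2H\gamma+H-1}$, which tends to infinity. If (\ref{norm}) holds, then $\|b_h\|\ge ch^{2H\gamma+H-1}$.
\end{proposition}

\begin{proof}
Let $a=h^{H\gamma}$ and, for a large fixed $p$,
\[
\sigma_h(x)=\begin{pmatrix}1+a\cos(ph^{-H}x_1)&0\\ a\sin(ph^{-H}x_1)&1\end{pmatrix}.
\]
Rescale time by $h$ and space by $h^H$. The drift becomes a function $\beta$ with $\|\beta\|=h^{1-H}\|b_h\|$. Let $\xi_k$ be the unit increments of $B^1$.

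Let $\Pi^a_k(x,\cdot)$ be the law of $x+(1+a\cos px)\xi_k$ modulo $2\pi/p$ under $E_{[k,k+1]}$. For $a\le\frac12$ these kernels have densities bounded below by a deterministic constant. So they contract measures of zero mass in total variation by a factor $\vartheta<1$. Their first two derivatives in $a$ have norm at most $Z$, and $\Pi^0_k$ preserves the uniform law $\mathfrak u$. It follows that $\mathfrak u\Pi^a_0\cdots\Pi^a_{n-1}$ has a first order expansion in $a$ with error $Za^2$, uniformly in $n$. This measure is within $2\vartheta^n+C\|\beta\|$ of the law of $X^1_n$ modulo $2\pi/p$ under $E_{[0,1]}\cdots E_{[n-1,n]}$. Differentiating the recursion with $\beta=0$ at $a=0$, with a uniform starting point, we get
\[
E[\xi_n\sin(pX_n^1)]=\frac{ap}2\sum_{j=1}^nE\big[\xi_0\xi_j\cos(p(\xi_0+\dots+\xi_{j-1}))\big]+O(a^2+\|\beta\|+\vartheta^n).
\]
The term $j=1$ equals $(2^{2H-1}-1)(1-p^2)e^{-p^2/2}$. The others are bounded by $2p^2j^{2H}e^{-p^2j^{2H}/2}$. So for large $p$ the series has a nonzero sum, and for some $c\neq0$,
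\[
E[X^2_n-X^2_0]=n\big(ca^2+O(a^3+\|\beta\|)\big)+O(a).
\]
Take $n=T/h$ and note that $na\to\infty$. Both assertions follow on returning to the original scale.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BK} J. Bricmont and A. Kupiainen. Random walks in asymmetric random environments. \emph{Comm. Math. Phys.} \textbf{142} (1991).

\bibitem{BGM} D. Brydges, G. Guadagni and P. K. Mitter. Finite range decomposition of Gaussian processes. \emph{J. Stat. Phys.} \textbf{115} (2004).

\bibitem{BM} O. Butkovsky and L. Mytnik. Weak uniqueness for singular stochastic equations. arXiv:2405.13780.

\bibitem{CM} R. Cioczek-Georges and B. B. Mandelbrot. Alternative micropulses and fractional Brownian motion. \emph{Stochastic Process. Appl.} \textbf{64} (1996).

\bibitem{Da} A. M. Davie. Differential equations driven by rough paths: an approach via discrete approximation. arXiv:0710.0772.

\bibitem{DR} A. Debussche and M. Romito. Existence of densities for the 3D Navier--Stokes equations driven by Gaussian noise. \emph{Probab. Theory Related Fields} \textbf{158} (2014).

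\bibitem{FP} N. Fournier and J. Printems. Absolute continuity for some one-dimensional processes. \emph{Bernoulli} \textbf{16} (2010).

\bibitem{Gu} M. Gubinelli. Controlling rough paths. \emph{J. Funct. Anal.} \textbf{216} (2004).

\bibitem{Ha} M. Hairer. A theory of regularity structures. \emph{Invent. Math.} \textbf{198} (2014).

\bibitem{HTV} M. Hinz, J. M. T\"olle and L. Viitasaari. Variability of paths and differential equations with $BV$-coefficients. arXiv:2003.11698.

\bibitem{HN} Y. Hu and D. Nualart. Differential equations driven by H\"older continuous functions of order greater than $1/2$. In \emph{Stochastic Analysis and Applications}, Abel Symposia 2, Springer, 2007.

\bibitem{Ja} S. Janson. \emph{Gaussian Hilbert Spaces}. Cambridge University Press, 1997.

\bibitem{La} Y. Lagelouze. Weak uniqueness for singular SDEs driven by additive fractional noise: the range $H>1/2$ and the time-inhomogeneous setting. arXiv:2612.32226.

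\bibitem{Le} K. L\^e. A stochastic sewing lemma and applications. \emph{Electron. J. Probab.} \textbf{25} (2020).

\bibitem{LR} Y. Le Jan and O. Raimond. Flows, coalescence and noise. \emph{Ann. Probab.} \textbf{32} (2004).

\bibitem{LNT} J. A. Le\'on, D. Nualart and S. Tindel. Young differential equations with power type nonlinearities. \emph{Stochastic Process. Appl.} \textbf{127} (2017).

\bibitem{Ly} T. Lyons. Differential equations driven by rough signals (I): an extension of an inequality of L. C. Young. \emph{Math. Res. Lett.} \textbf{1} (1994).

\bibitem{MM} T. Matsuda and A. Mayorcas. Pathwise uniqueness for multiplicative Young and rough differential equations driven by fractional Brownian motion. arXiv:2312.06473.

\bibitem{MP} T. Matsuda and N. Perkowski. An extension of the stochastic sewing lemma and applications to fractional stochastic calculus. arXiv:2206.01686.

\bibitem{NR} D. Nualart and A. R\u{a}\c{s}canu. Differential equations driven by fractional Brownian motion. \emph{Collect. Math.} \textbf{53} (2002).

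\bibitem{SV} D. W. Stroock and S. R. S. Varadhan. \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{SZ} A.-S. Sznitman and O. Zeitouni. An invariance principle for isotropic diffusions in random environment. \emph{Invent. Math.} \textbf{164} (2006).

\bibitem{TV} S. Torres and L. Viitasaari. Stochastic differential equations with discontinuous diffusions. arXiv:1908.03183.

\end{thebibliography}

\end{document}
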